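\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{ques}[lemma]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\CC}{\mathcal C}
\newcommand{\X}{\mathfrak X}
\newcommand{\dd}{\mathrm d}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\id}{\mathrm{id}}

\title{The Lie group of a singular foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
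We prove that every locally real analytic singular foliation on a closed manifold is the Lie algebra of a regular Fr\'echet Lie group, namely its group of inner symmetries. As a consequence, the smooth diffeomorphisms that preserve a coherent real analytic subset, or that leave a real analytic map invariant, form a Lie group, whatever the singularities. Our chart is a transversal to the bi-vertical foliation in the space of sections of a bi-submersion. Its construction uses a paradifferential correction of the obvious linear slice, together with a division theorem for analytic matrices that loses a fixed number of derivatives.
\end{abstract}

\tableofcontents

\section*{Introduction}

Following \cite{AS}, a singular foliation on a closed manifold $M$ is a finitely generated $C^\infty(M)$-module $\F$ of vector fields that is stable under the bracket. Group actions, Lie algebroids and Poisson structures provide examples, and so do the vector fields tangent to an analytic subspace or to the fibers of an analytic map; see \cite{LLR}. A singular foliation is in particular an infinite-dimensional Lie algebra. The flows of its time-dependent vector fields form a group $\Inn(\F)$, the group of \emph{inner symmetries}. Since the diffeomorphism group $\Diff(M)$ is a Lie group with Lie algebra $\X(M)$, one is led to the following question.

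\begin{ques}\label{q1}
Is $\Inn(\F)$ a Lie group with Lie algebra $\F$?
\end{ques}

This is an instance of the integration problem for Lie subalgebras of $\X(M)$. No general theorem applies to it, because the Frobenius theorem is not available in Fr\'echet spaces \cite{Omori,Milnor,Neeb}. The answer is positive for regular foliations \cite{Omori}. When $\F$ is a projective module, it is the module of sections of a Lie algebroid that integrates to a Lie groupoid \cite{Debord1}, and the question belongs to the theory of groups of bisections \cite{Rybicki,SW}. In these cases the model space is the space of all sections of a vector bundle. As far as we know, Question \ref{q1} has remained open for non-projective modules, even for those with polynomial generators.

Closely related is a question that does not mention foliations at all.

\begin{ques}\label{q2}
Do the diffeomorphisms that preserve a singular subset $Y\subset M$ form a Lie group? Do those that leave a singular map $f\colon M\to N$ invariant?
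\end{ques}

Lie group structures are known for diffeomorphisms preserving a submanifold \cite{EM}, for manifolds with corners \cite{Michor}, and for convex polytopes \cite{Glockner}. Sergeraert \cite{Sergeraert} used the Nash--Moser method to study the action of $\Diff(M)$ on functions of finite codimension. For automorphisms of complex analytic germs, see \cite{HM} and \cite[\S13.4.5]{GN}.

We answer Question \ref{q1} positively for every locally real analytic singular foliation. We then answer Question \ref{q2} positively for every coherent real analytic subset and every real analytic map. The singularities are arbitrary, and the diffeomorphisms are of class $C^\infty$.

The method comes from the construction by Laurent-Gengoux and Louis \cite{LL} of a finite-dimensional higher groupoid integrating $\F$. They use the bi-submersions of Androulidakis and Skandalis \cite{AS} as charts. These charts are redundant, and the period bounding lemma shows, as in \cite{Debord2}, that the redundancy is locally given by the leaves of the \emph{bi-vertical} foliation. This foliation is controlled by a geometric resolution of $\F$, and the redundancy is cut down by passing to a transversal. We apply the same scheme to the \emph{space of sections} of a bi-submersion. If $X_1,\dots,X_d$ generate $\F$, the formula
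\[
\Phi_a(x)=\exp\Big(\sum_i a_i(x)X_i\Big)(x),\qquad a\in C^\infty(M,\R^d),
\]
in which the coefficients are frozen at $x$, parametrizes inner symmetries. Near $0$, two sections give the same symmetry exactly when they lie on the same bi-vertical leaf. The leaf through $0$ is tangent to the module $\K$ of relations between the $X_i$. A transversal to these leaves will be a chart of $\Inn(\F)$.

Two difficulties appear that have no finite-dimensional counterpart. First, $\K$ needs a complement. A continuous projection onto $\K$ exists by Bierstone and Schwarz \cite{BS}, but we need one that loses a fixed number of derivatives, and we have to construct it. Second, because of this loss, a linear complement has no reason to remain transverse to the nearby leaves. We bend it by integrating a Maurer--Cartan form along the path of regularizations of $a$. The defect of transversality then becomes a smoothing operator, which absorbs the loss. Behind this is Bony's observation that a paraproduct is as regular as its high-frequency factor \cite{Bony}; its link with the Nash--Moser method is due to H\"ormander \cite{Ho3}.

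The result has two limitations. We do not settle Question \ref{q1} for all smooth singular foliations, but only for those that admit a projection as above. Moreover, we do not claim that our Lie groups carry the topology induced by $\Diff(M)$. For $\Inn(\F)$ this already fails for an irrational linear foliation of a torus.

The paper is organized as follows. In \S\ref{sec:1}, we recall the definitions and the classical theorems that we use. The main results are stated in \S\ref{sec:2} and proved in \S\ref{sec:3}, and examples are given in \S\ref{sec:4}. Appendix \ref{app:A} contains the material on bi-submersions, and Appendix \ref{app:B} contains the division theorem.

\subsubsection*{Some conventions}
\begin{itemize}
\item $M$ is a compact smooth manifold without boundary, of dimension $n$.
\item $\|\cdot\|_k$ is a $C^k$ norm. The constants $C$ and $C_k$ may change from line to line.
\item A map between Fr\'echet manifolds is smooth if and only if it sends smooth curves to smooth curves, and a smooth curve in $C^\infty(M)$ is a smooth function on $\R\times M$ \cite{KM}. Thus compositions, inverses and solutions of ordinary differential equations depend smoothly on their data.
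\item The \emph{generator} of a smooth curve $\varphi_\tau$ in $\Diff(M)$ is the curve $v_\tau$ in $\X(M)$ defined by $\partial_\tau\varphi_\tau=v_\tau\circ\varphi_\tau$. As usual, the Lie algebra of $\Diff(M)$ is $\X(M)$ with the opposite of the bracket of vector fields. The same sign is understood for $\F$.
\end{itemize}

\section{Singular foliations and their symmetries}\label{sec:1}

Let $\F$ be a singular foliation on $M$ with generators $X_1,\dots,X_d$. We set
\[
\Gamma=C^\infty(M,\R^d),\qquad \rho\colon\Gamma\to\F,\quad a\mapsto\sum_i a_iX_i,\qquad \K=\ker\rho .
\]
Writing $\rho_x\colon\R^d\to T_xM$ for the evaluation at $x$, we see that $\K$ consists of the sections $\sigma$ with $\sigma(x)\in\ker\rho_x$ for all $x$. We give $\F$ the Fr\'echet topology of $\Gamma/\K$, which does not depend on the generators.

\begin{definition}
A \emph{symmetry} of $\F$ is a diffeomorphism $\varphi$ such that $\varphi_*\F=\F$. Symmetries form a group $\Sym(\F)$. We denote by $\Inn(\F)$ the set of time-one flows of the vector fields $\rho(u_\tau)$, where $\tau\mapsto u_\tau$ is a smooth curve in $\Gamma$.
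\end{definition}

\begin{definition}[\cite{LLS,LR}]
$\F$ is \emph{locally real analytic} if every point has a smooth chart in which $\F$ is generated by finitely many real analytic vector fields. The changes of charts need not be analytic.
\end{definition}

\subsection{Analytic matrices acting on smooth functions}

\begin{theorem}[Malgrange; {\cite[Ch.~VI]{Malgrange}, \cite[Ch.~VI]{Tougeron}}]\label{thm:malgrange}
Let $P$ be a matrix of real analytic functions, with real or complex values, on an open set $\Omega\subset\R^N$.
\begin{enumerate}
\item The image of $P$, acting on vectors of smooth functions on $\Omega$, is closed in the $C^\infty$ topology.
\item Suppose that the columns of an analytic matrix $P_1$ generate, at each point of $\Omega$, the analytic germs $w$ such that $Pw=0$. Then every smooth solution of $Pw=0$ on an open subset of $\Omega$ has the form $P_1w'$ with $w'$ smooth.
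\end{enumerate}
\end{theorem}

By Oka's coherence theorem, a matrix $P_1$ as in item 2 exists near every point. If $P$ is holomorphic, then $P_1$ can be chosen holomorphic, since $\mathbb C\{z,\bar z\}$ is flat over $\mathbb C\{z\}$. Iterating this construction gives a local geometric resolution in the sense of \cite{LLS}.

\subsection{Tame maps and regular Lie groups}

A continuous map $\Xi$ from an open subset of $\Gamma^j$ to $\Gamma$ is \emph{tame} if, near each point, it satisfies $\|\Xi(u)\|_k\le C_k(1+\|u\|_{k+r})$ for all large $k$, with $r$ independent of $k$. It is \emph{smooth tame} if it is smooth and all its derivatives are tame. Both classes are stable under composition. Pointwise maps $a\mapsto R(x,a(x))$, with $R$ smooth, are smooth tame. If $R(x,\lambda)$ is a smooth family of multilinear maps and $a$ takes its values in a fixed compact set, then
\begin{equation}\label{eq:moser}
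\|R(a)(g_1,\dots,g_j)\|_k\le C_k\Big(\sum_i\|g_i\|_k\prod_{l\ne i}\|g_l\|_0+\|a\|_k\prod_l\|g_l\|_0\Big).
\end{equation}
These facts are in \cite[II.2]{Hamilton}.

\begin{theorem}[Nash--Moser; {\cite[II.3.1.1 and III.1.1.1]{Hamilton}}]\label{thm:NM}
Let $\Xi$ be a smooth tame map from an open subset of $\Gamma$ to $\Gamma$. Assume that every $D\Xi(u)$ is invertible and that $(u,g)\mapsto D\Xi(u)^{-1}g$ is continuous and tame. Then $\Xi$ is locally invertible, and its local inverses are smooth tame.
\end{theorem}

We fix smoothing operators $S_\theta\colon\Gamma\to\Gamma$ for $\theta\ge0$. They are linear, piecewise $C^1$ in $\theta$, and satisfy $S_0=0$, $\lim_{\theta\to\infty}S_\theta u=u$, and
\begin{equation}\label{eq:smoothing}
\|S_\theta u\|_k\le C_{k,l}(1+\theta)^{\max(k-l,0)}\|u\|_l,\qquad
\|\partial_\theta S_\theta u\|_k\le C_{k,l}(1+\theta)^{k-l-1}\|u\|_l
\end{equation}
for all $k,l\geq0$. For $\theta\ge1$, take the usual operators of \cite[Appendix A]{Ho2}, glued by a partition of unity. For $\theta\le1$, put $S_\theta=\theta S_1$.

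A Lie group is \emph{regular} \cite{Milnor} if every smooth curve from $[0,1]$ to its Lie algebra is the right logarithmic derivative of a smooth curve starting at the unit, and if the endpoint depends smoothly on the given curve. We shall use the following local criterion \cite[Theorem II.2.1]{Neeb}. Suppose that a subset of a group $G$, containing the unit, is identified with an open set of a Fr\'echet space. Suppose that the product, the inverse, and the conjugation by each element of $G$ are defined in this chart and smooth near the unit. Then $G$ has a unique Lie group structure for which this identification is a chart near the unit.

\section{Main results}\label{sec:2}

We first isolate the property of $\F$ on which the construction rests.

\begin{definition}\label{def:tame}
$\F$ is \emph{tame} if there are an integer $r\geq0$ and a linear map $s\colon\F\to\Gamma$ such that $\rho\circ s=\id$ and
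\[
\|s(\rho(a))\|_k\le C_k\|a\|_{k+r}\qquad\text{for all } a\in\Gamma,\ k\ge0 .
\]
\end{definition}

Two systems of generators are expressed in terms of each other by smooth matrices, so this property does not depend on the generators. Note that the right-hand side involves $a$, and not $\rho(a)$.

\begin{theorem}\label{thm:main}
Let $\F$ be a tame singular foliation on a closed manifold $M$. Then $\Sym(\F)$ is a regular Fr\'echet Lie group, with the following properties.
\begin{enumerate}
\item Its Lie algebra is $\F$. The inclusion $\Sym(\F)\to\Diff(M)$ is smooth, and its differential at the unit is the inclusion $\F\to\X(M)$.
\item A curve in $\Sym(\F)$ is smooth if and only if it is smooth in $\Diff(M)$ and its generator is a smooth curve in $\F$.
\item Its identity component is $\Inn(\F)$.
\end{enumerate}
\end{theorem}

By item 2, the Lie group structure does not depend on any choice.

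\begin{theorem}\label{thm:analytic}
Every locally real analytic singular foliation $\F$ on $M$ is tame. It is moreover closed in $\X(M)$ and carries the induced topology. In particular, $\Inn(\F)$ is a regular Fr\'echet Lie group with Lie algebra $\F$.
\end{theorem}

The closedness is a known consequence of Theorem \ref{thm:malgrange}; see \cite{LR}. Tameness is proved in Appendix \ref{app:B}.

\begin{corollary}\label{cor:stab}
Let $I_1,\dots,I_e$ be finitely generated ideals of $C^\infty(M)$, and let $f\colon M\to N$ be a smooth map. Assume that near every point of $M$ there are smooth charts of $M$ and $N$ in which $f$ is real analytic and each $I_j$ has finitely many real analytic generators. Then
\[
G=\{\varphi\in\Diff(M)\mid \varphi^*I_j=I_j\text{ for all }j,\ \ f\circ\varphi=f\}
\]
is a regular Fr\'echet Lie group with Lie algebra
\[
\F=\{v\in\X(M)\mid v(I_j)\subset I_j\text{ for all }j,\ \ Tf\circ v=0\}.
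\]
A map from a Fr\'echet manifold to $G$ is smooth if and only if it is smooth as a map to $\Diff(M)$.
\end{corollary}

Let $Y$ be a closed coherent analytic subset of a real analytic manifold. The smooth functions vanishing on $Y$ are then locally generated by the analytic ones \cite[Theorem VI.3.10]{Malgrange}. Corollary \ref{cor:stab} therefore applies to the group $\{\varphi\mid\varphi(Y)=Y\}$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:3}

Let $s$ and $r$ be as in Definition \ref{def:tame}, and put
\[
q=s\circ\rho,\qquad p=\id-q,\qquad \CC=q(\Gamma).
\]
Then $p$ and $q$ are projections that lose at most $r$ derivatives. We have $\Gamma=\CC\oplus\K$, and $\rho\colon\CC\to\F$ is an isomorphism of Fr\'echet spaces.

\subsection{The bi-vertical leaves in the space of sections}

We collect what is needed from Appendix \ref{app:A}. For $\lambda\in\R^d$, let $t(x,\lambda)$ be the time-one flow of $\sum_i\lambda_iX_i$ starting from $x$, and set $\Phi_a(x)=t(x,a(x))$. Lemma \ref{lem:omega} provides a smooth matrix $\omega(x,\lambda)$ with $\omega(x,0)=\id$. We write $\omega(a)$ for the matrix function $x\mapsto\omega(x,a(x))$. Lemma \ref{lem:bv} provides a pointwise operation
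\[
(\sigma\cdot a)(x)=\beta\big(x,a(x),\sigma(x)\big),\qquad 0\cdot a=a,
\]
defined for $a$ and $\sigma$ near $0$ in $\Gamma$, with the following properties.
\begin{enumerate}
\item[(B1)] $\Phi_{\sigma\cdot a}=\Phi_a$ if and only if $\sigma\in\K$.
\item[(B2)] There is a continuous map $(a,b)\mapsto\sigma(a,b)$, defined near $(0,0)$ and vanishing there, such that $b=\sigma(a,b)\cdot a$.
\item[(B3)] The derivative of $(a,\sigma)\mapsto\sigma\cdot a$ has the form $(h,\eta)\mapsto A\,(\omega(a)h+J\eta)$. Here $A$ and $J$ are invertible matrices that depend smoothly on $(x,a(x),\sigma(x))$. If $\sigma\in\K$, then $J\K=\K$.
\end{enumerate}
The sets $\{\sigma\cdot a\mid\sigma\in\K\text{ near }0\}$ are the local bi-vertical leaves. The tangent space at $a$ of such a leaf is $\omega(a)^{-1}\K$.

\subsection{A primitive of $\omega$ up to a smoothing operator}

If $\omega$ were the derivative of a map $\kappa$ on $\Gamma$, then $\kappa$ would straighten the leaves. In general $\omega$ is not closed. We integrate it nevertheless, along the path $a_\theta=S_\theta a$ that runs from $0$ to $a$:
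\begin{equation}\label{eq:kappa}
\kappa(a)=\int_0^\infty\omega(a_\theta)\,\dot a_\theta\,\dd\theta,\qquad \dot a_\theta=\partial_\theta S_\theta a .
\end{equation}

\begin{proposition}\label{prop:kappa}
The map $\kappa$ is smooth tame on $\{\|a\|_1<1\}$, and $\kappa(0)=0$. Its derivative is
\begin{equation}\label{eq:dkappa}
D\kappa(a)h=\omega(a)h+E(a)h,
\end{equation}
where
\begin{equation}\label{eq:E}
\|E(a)h\|_k\le C_k\,\|a\|_{k+1}\,\|h\|_0\qquad\text{for all }k\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:smoothing},
\[
\|S_\theta u\|_k\le C_k\|u\|_k,\qquad \|\partial_\theta S_\theta u\|_k\le C_k(1+\theta)^{-2}\|u\|_{k+1}.
\]
Differentiate the integrand of \eqref{eq:kappa} in the directions $h_1,\dots,h_j$, with $j\geq0$. The result is a finite sum of multilinear expressions $R(a_\theta)(\dots)$. In each of them, exactly one argument is $\dot a_\theta$ or some $\partial_\theta S_\theta h_i$, and the other arguments are among the $S_\theta h_i$. By \eqref{eq:moser}, the $C^k$ norm of such an expression is at most
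\[
C_k(1+\theta)^{-2}\Big(\sum_i\|h_i\|_{k+1}\prod_{l\neq i}\|h_l\|_1+\|a\|_{k+1}\prod_l\|h_l\|_1\Big).
\]
By dominated convergence, $\kappa$ is smooth and all its derivatives are tame.

Let $h_\theta=S_\theta h$. Let $\partial_\xi\omega$ be the derivative of $\omega(x,\lambda)$ in the direction $\xi\in\R^d$, and put
\[
\Omega(\xi,\eta)=(\partial_\xi\omega)\eta-(\partial_\eta\omega)\xi .
\]
The derivative of the integrand in the direction $h$ is
\[
(\partial_{h_\theta}\omega)(a_\theta)\,\dot a_\theta+\omega(a_\theta)\dot h_\theta
=\frac{\dd}{\dd\theta}\big(\omega(a_\theta)h_\theta\big)+\Omega(a_\theta)(h_\theta,\dot a_\theta).
\]
Since $h_0=0$, integration gives \eqref{eq:dkappa} with
\[
E(a)h=\int_0^\infty\Omega(a_\theta)(h_\theta,\dot a_\theta)\,\dd\theta .
\]
By \eqref{eq:moser}, the $C^k$ norm of this last integrand is at most
\[
C_k\big(\|h_\theta\|_k\|\dot a_\theta\|_0+\|h_\theta\|_0\|\dot a_\theta\|_k+\|a_\theta\|_k\|h_\theta\|_0\|\dot a_\theta\|_0\big).
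\]
For the first term, we use
\[
\|h_\theta\|_k\le C_k(1+\theta)^k\|h\|_0,\qquad \|\dot a_\theta\|_0\le C_k(1+\theta)^{-k-2}\|a\|_{k+1}.
\]
For the other two, we use the bounds at the beginning of the proof and $\|a\|_1<1$. Each of the three terms is at most $C_k(1+\theta)^{-2}\|a\|_{k+1}\|h\|_0$. This proves \eqref{eq:E}.
\end{proof}

Estimate \eqref{eq:E} places all derivatives on $a$ and none on $h$. This is why composing $E(a)$ with $p$ does no harm.

\begin{lemma}\label{lem:invert}
Let $L$ be $\id$ or $p$. If $\|a\|_{r+1}$ is small enough, then $\omega(a)+LE(a)$ is invertible on $\Gamma$. The map $(a,g)\mapsto(\omega(a)+LE(a))^{-1}g$ is continuous and tame.
\end{lemma}

\begin{proof}
Put $T(a)=\omega(a)^{-1}LE(a)$. By \eqref{eq:E} and \eqref{eq:moser},
\[
\|T(a)h\|_k\le C_k\|a\|_{k+r+1}\|h\|_0 .
\]
If $\|a\|_{r+1}$ is small, then $\|T(a)h\|_0\le\frac12\|h\|_0$. Hence, for $j\ge1$,
\[
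\|T(a)^jg\|_k\le C_k\,2^{1-j}\|a\|_{k+r+1}\|g\|_0 .
\]
The series $\sum_j(-T(a))^jg$ therefore converges in every $C^k$ norm, locally uniformly in $(a,g)$. Its sum is continuous in $(a,g)$, inverts $\id+T(a)$, and has $C^k$ norm at most $\|g\|_k+C_k\|a\|_{k+r+1}\|g\|_0$. It remains to compose with the pointwise map $g\mapsto\omega(a)^{-1}g$.
\end{proof}

\subsection{A transversal to the bi-vertical leaves}

\begin{proposition}\label{prop:transversal}
There are open neighborhoods $\mathcal O\subset\CC$ and $\mathcal V\subset\Gamma$ of $0$, and smooth maps $\Theta\colon\mathcal O\to\Gamma$ and $\pi\colon\mathcal V\to\mathcal O$ fixing $0$, such that:
\begin{enumerate}
\item $D\Theta(0)$ is the inclusion of $\CC$ in $\Gamma$;
\item the map $\psi\colon c\mapsto\Phi_{\Theta(c)}$ is injective on $\mathcal O$;
\item $\Phi_b=\psi(\pi(b))$ for all $b\in\mathcal V$.
\end{enumerate}
\end{proposition}

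\begin{proof}
\textbf{Step 1: the candidate.} By Proposition \ref{prop:kappa}, Lemma \ref{lem:invert} with $L=\id$, and Theorem \ref{thm:NM}, the map $\kappa$ has a smooth tame local inverse $\Theta$ near $0$. We have $\Theta(0)=0$ and $D\Theta(0)=\id$. Our transversal is the image of $\CC$ under $\Theta$. For $u\in\Gamma$ near $0$, define
\[
\Xi(u)=(pu)\cdot\Theta(qu).
\]
This map is smooth tame, and $\Xi(0)=0$.

\medskip\noindent
\textbf{Step 2: the candidate is transverse to all nearby leaves.} Fix $u$ near $0$, and put $a=\Theta(qu)$. We solve the equation $D\Xi(u)w=g$.

Take as unknowns $h=D\Theta(qu)\,qw$ and $\eta=pw$. Since $D\Theta(qu)$ is the inverse of $D\kappa(a)$, giving $w$ is the same as giving a pair $(h,\eta)$ with $D\kappa(a)h\in\CC$ and $\eta\in\K$. By (B3) and \eqref{eq:dkappa}, the equation becomes the system
\begin{equation}\label{eq:system}
\omega(a)h+J\eta=A^{-1}g,\qquad p\big(\omega(a)h+E(a)h\big)=0,\qquad\eta\in\K .
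\end{equation}
Since $pu\in\K$, we have $J\K=\K$. For a given $h$, an element $\eta\in\K$ solving the first equation thus exists if and only if
\[
q\big(\omega(a)h\big)=q(A^{-1}g),
\]
and it is then unique. This condition and the second equation of \eqref{eq:system} are the $q$-component and the $p$-component of the single equation
\[
\big(\omega(a)+pE(a)\big)h=q(A^{-1}g).
\]
By Lemma \ref{lem:invert} with $L=p$, this equation has a unique solution $h$. Hence $D\Xi(u)$ is invertible, and
\[
D\Xi(u)^{-1}g=D\kappa(a)h+J^{-1}\big(A^{-1}g-\omega(a)h\big).
\]
The right-hand side is a composition of continuous tame maps of $(u,g)$.

\medskip\noindent
\textbf{Step 3: the candidate meets each local leaf exactly once.} By Theorem \ref{thm:NM}, $\Xi$ is a diffeomorphism from a neighborhood $\mathcal U$ of $0$ onto a neighborhood of $0$. Put $\pi=q\circ\Xi^{-1}$. If $b=\Xi(u)$, then (B1) gives
\[
\Phi_b=\Phi_{\Theta(qu)}=\psi(\pi(b)).
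\]

By (B2), we can choose $\mathcal O\subset\CC\cap\mathcal U$ so small that, for all $c,c'\in\mathcal O$, the section $\sigma=\sigma(\Theta(c),\Theta(c'))$ is defined, (B1) applies to it, and $c+\sigma\in\mathcal U$. Suppose that $\psi(c)=\psi(c')$. Then $\sigma\in\K$ by (B1), so
\[
\Xi(c+\sigma)=\sigma\cdot\Theta(c)=\Theta(c')=\Xi(c').
\]
It follows that $c+\sigma=c'$. Applying $q$ gives $c=c'$. We finish by taking $\mathcal V=\pi^{-1}(\mathcal O)$.
\end{proof}

\subsection{Conclusion}

\textbf{The Lie group structure.} By Lemma \ref{lem:operations}, after shrinking $\mathcal O$ and $\mathcal V$, the map $\psi$ takes its values in $\Sym(\F)$. With the notation of that lemma, Proposition \ref{prop:transversal} gives, for each $\varphi\in\Sym(\F)$ and for $c,c'$ near $0$,
\begin{align*}
\psi(c)\circ\psi(c')&=\psi\big(\pi(\Theta(c)*\Theta(c'))\big),\\
\psi(c)^{-1}&=\psi\big(\pi(\Theta(c)^\dagger)\big),\\
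\varphi^{-1}\circ\psi(c)\circ\varphi&=\psi\big(\pi(\varphi^\#\Theta(c))\big).
\end{align*}
The arguments of $\psi$ on the right are smooth in $c$ and $c'$. By the local criterion of \S\ref{sec:1}, $\Sym(\F)$ is a Lie group with chart $\psi^{-1}$.

Its inclusion in $\Diff(M)$ is a homomorphism that is smooth near the unit, hence smooth. The differential at the unit is $\rho|_\CC$, which is an isomorphism onto $\F$. This proves item 1.

\medskip\noindent
\textbf{Regularity.} Let $v\colon[0,1]\to\F$ be a smooth curve, and put $u_\tau=s(v_\tau)$. Assume first that $v$ is near $0$. With $W$ as in Appendix \ref{app:A}, solve for each $x$ the equation
\[
W(x,\ell_\tau(x))\,\partial_\tau\ell_\tau(x)=u_\tau\big(t(x,\ell_\tau(x))\big),\qquad\ell_0(x)=0 .
\]
The solution depends smoothly on $v$ and vanishes for $v=0$. Hence $\ell_\tau\in\mathcal V$ for all $\tau$ when $v$ is near $0$. By \eqref{eq:lift}, $\Phi_{\ell_\tau}$ is the flow of $v$. Since $\Phi_{\ell_\tau}=\psi(\pi(\ell_\tau))$, this flow is a smooth curve in $\Sym(\F)$ and depends smoothly on $v$. By item 1, its right logarithmic derivative is $v$.

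Now let $v$ be arbitrary. For $N$ large, all the curves $\tau\mapsto N^{-1}v_{\tau_0+\tau/N}$, with $0\le\tau_0\le1-1/N$, lie in the neighborhood of $0$ just considered. The same $N$ works for all curves near $v$. The flow of $v$ is therefore a smooth curve in $\Sym(\F)$ on every interval of length $1/N$, hence on $[0,1]$. Its endpoint is a product of $N$ factors that depend smoothly on $v$. So $\Sym(\F)$ is regular.

\medskip\noindent
\textbf{Items 2 and 3.} The generator of a smooth curve in $\Sym(\F)$ is its right logarithmic derivative, which is a smooth curve in $\F$. The converse follows from regularity and from the uniqueness of flows. This proves item 2. Smooth curves in $\F$ are exactly the images under $\rho$ of smooth curves in $\Gamma$, since $s$ is continuous. Thus $\Inn(\F)$ is the set of endpoints of smooth curves starting at the unit, which is the identity component. Theorem \ref{thm:main} is proved.\qed

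\subsection{Proof of Corollary \ref{cor:stab}}

The module $\F$ is stable under the bracket. In a chart where $I_j$ has analytic generators $g_{j\alpha}$, its elements are the $v$-components of the smooth solutions $(v,z)$ of the analytic linear system
\[
v(g_{j\alpha})=\sum_\gamma z_{j\alpha\gamma}\,g_{j\gamma},\qquad Tf\circ v=0 .
\]
By item 2 of Theorem \ref{thm:malgrange}, $\F$ locally has finitely many analytic generators. A partition of unity shows that it is finitely generated. So $\F$ is a locally real analytic singular foliation, and Theorems \ref{thm:main} and \ref{thm:analytic} apply. Clearly $G\subset\Sym(\F)$.

Let $\varphi_\tau$ be the flow of $\sum_iu_{\tau,i}X_i$. It satisfies $f\circ\varphi_\tau=f$. Let $g$ be a column of global generators of $I_j$. Then $X_i(g)=Z_ig$ for some smooth matrices $Z_i$, so $g\circ\varphi_\tau$ solves a linear differential equation in $\tau$. Hence $g\circ\varphi_\tau=Z_\tau g$ with $Z_\tau$ smooth and invertible. This shows that $\Inn(\F)\subset G$. Therefore $G$ is an open subgroup of $\Sym(\F)$, and it is regular with Lie algebra $\F$.

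Finally, let $\varphi_\tau$ be a curve in $G$ that is smooth in $\Diff(M)$, with generator $v_\tau$. For $g\in I_j$, the function $v_{\tau_0}(g)$ is the derivative at $\tau_0$ of the curve $g\circ\varphi_\tau\circ\varphi_{\tau_0}^{-1}$, which lies in $I_j$. Since $I_j$ is closed by Theorem \ref{thm:malgrange}, we get $v_{\tau_0}(g)\in I_j$. Also $Tf\circ v_{\tau_0}=0$. Thus $v$ takes its values in $\F$, and it is smooth there because $\F$ is a closed subspace of $\X(M)$. By item 2 of Theorem \ref{thm:main}, $\varphi_\tau$ is smooth in $G$. Since smoothness is tested on curves, the last assertion follows.\qed

\section{Examples}\label{sec:4}

\begin{enumerate}
\item Let $SO(3)$ act on $S^3$ by rotations fixing two poles, and let $\F$ be generated by the infinitesimal action. The leaves have dimension at most two, while three generators are needed at the poles, so $\F$ is not projective.

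The usual charts of $\Diff(S^3)$ do not restrict to charts of $\Inn(\F)$. Indeed, in linear coordinates at a pole, inner symmetries preserve $|x|$. On the other hand, for any connection and any non-zero infinitesimal rotation $X$,
\[
|\exp_x(X(x))|^2=|x|^2+|X(x)|^2+O(|x|^3).
\]
Theorem \ref{thm:analytic} shows that $\Inn(\F)$ is nevertheless a Lie group.

\item Theorem \ref{thm:analytic} applies to the image of the anchor of any real analytic Lie algebroid over a closed manifold, integrable or not. This includes real analytic Lie algebra actions and the singular foliation $\pi^\sharp(\Omega^1(M))$ of a real analytic Poisson structure.

\item Corollary \ref{cor:stab} applies to the stabilizer of every real analytic function on a closed manifold, including functions whose critical set is singular and of positive dimension. It also applies to the diffeomorphisms that preserve each orbit of a compact group acting orthogonally on a sphere. In that case, take for $f$ a system of generators of the invariant polynomials.

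\item Tame foliations need not be locally real analytic. Let $\F$ be generated on the circle by $g\,\partial_x$, where $g$ is positive on an open arc and vanishes on the complementary closed arc of positive length. A foliation of this type has no geometric resolution; see \cite{LL}. The vector field $ag\,\partial_x$ determines the restriction of $a$ to the support of $g$. Applying Seeley's extension operator \cite{Seeley} to this restriction gives a map $s$ as in Definition \ref{def:tame}, with $r=0$. So Theorem \ref{thm:main} applies.
\end{enumerate}

\appendix

\section{The path holonomy bi-submersion}\label{app:A}

Near the zero section, the maps $(x,\lambda)\mapsto x$ and $(x,\lambda)\mapsto t(x,\lambda)$ form the path holonomy bi-submersion of \cite{AS}. The lemmas below are explicit forms of results of \cite{AS,Debord2,LL}. We prove them because we need smooth formulas. They do not use tameness. Write $X_\lambda=\sum_i\lambda_iX_i$ and $e^\lambda=t(\cdot,\lambda)$. By compactness of $M$, the word ``small'' can be understood uniformly in $x$.

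\subsection{The Maurer--Cartan form}

\begin{lemma}\label{lem:omega}
There are smooth $d\times d$ matrices $Y(x,\lambda)$ and $\omega(x,\lambda)$, equal to $\id$ for $\lambda=0$ and with $Y$ invertible, such that
\begin{equation}\label{eq:omega}
\rho_{t(x,\lambda)}=T_xe^\lambda\circ\rho_x\circ Y(x,\lambda),\qquad
D_\lambda t(x,\lambda)=T_xe^\lambda\circ\rho_x\circ\omega(x,\lambda).
\end{equation}
\end{lemma}

\begin{proof}
Write $[X_\lambda,X_i]=\sum_jc_{ji}(\cdot,\lambda)X_j$, where the matrix $c$ is smooth and linear in $\lambda$. The maps
\[
Z_\tau=(T_xe^{\tau\lambda})^{-1}\circ\rho_{e^{\tau\lambda}(x)}
\]
satisfy $\dot Z_\tau=Z_\tau\,c(e^{\tau\lambda}(x),\lambda)$ and $Z_0=\rho_x$. Hence $Z_\tau=\rho_xY_\tau$, where $Y_\tau$ solves the same equation with $Y_0=\id$. The variation formula for flows gives
\[
D_\lambda t=T_xe^\lambda\int_0^1Z_\tau\,\dd\tau .
\]
Take $Y=Y_1$ and $\omega=\int_0^1Y_\tau\,\dd\tau$.
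\end{proof}

Put $W=Y^{-1}\omega$, so that $D_\lambda t=\rho_{t(x,\lambda)}\circ W$. The matrices $\omega$ and $W$ are invertible for small $\lambda$. For any curve $\ell(\tau)$ in $\R^d$, the curve $y(\tau)=t(x,\ell(\tau))$ satisfies
\begin{equation}\label{eq:lift}
\dot y=\rho_y\big(W(x,\ell)\,\dot\ell\,\big).
\end{equation}

\subsection{The bi-vertical leaves}

For small $\lambda,\sigma\in\R^d$, define $\beta(x,\lambda,\sigma)=\ell(1)$, where
\[
\omega(x,\ell)\,\dot\ell=\sigma,\qquad\ell(0)=\lambda .
\]
Then $\beta(x,\lambda,0)=\lambda$. At $\lambda=\sigma=0$, both $D_\lambda\beta$ and $D_\sigma\beta$ are the identity.

\begin{lemma}\label{lem:bv}
The following statements hold for small $\lambda,\lambda',\sigma$.
\begin{enumerate}
\item $t(x,\beta(x,\lambda,\sigma))=t(x,\lambda)$ if and only if $\sigma\in\ker\rho_x$.
\item There is a smooth map $\sigma(x,\lambda,\lambda')$, vanishing for $\lambda=\lambda'=0$, such that $\beta(x,\lambda,\sigma(x,\lambda,\lambda'))=\lambda'$.
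\item The matrices
\[
A=D_\lambda\beta\;\omega(x,\lambda)^{-1},\qquad J=A^{-1}D_\sigma\beta
\]
are invertible. If $\sigma\in\ker\rho_x$, then $J(\ker\rho_x)=\ker\rho_x$.
\end{enumerate}
\end{lemma}

Applied at every point $x$, these three statements give (B1), (B2) and (B3).

\begin{proof}
Item 1 is a form of the period bounding lemma. Embed $M$ in some $\R^N$. By \eqref{eq:omega},
\[
t(x,\beta(x,\lambda,\sigma))-t(x,\lambda)=\Big(\int_0^1T_xe^{\ell(\tau)}\,\dd\tau\Big)\rho_x(\sigma).
\]
The integral is a linear map $T_xM\to\R^N$ close to the inclusion. It is therefore injective, which proves item 1. Item 2 is the implicit function theorem.

For item 3, the matrices $A$ and $J$ are close to the identity, hence invertible. By item 1, the identity $t(x,\beta(x,\lambda,\sigma))=t(x,\lambda)$ holds for all small $\lambda\in\R^d$ and $\sigma\in\ker\rho_x$. Differentiate it in $\lambda$, and then in a direction $\eta\in\ker\rho_x$:
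\[
D_\lambda t(x,\beta)\,D_\lambda\beta=D_\lambda t(x,\lambda),\qquad D_\lambda t(x,\beta)\,D_\sigma\beta\,\eta=0 .
\]
It follows that $D_\lambda t(x,\lambda)(D_\lambda\beta)^{-1}D_\sigma\beta\,\eta=0$. By \eqref{eq:omega}, this means $\rho_x(J\eta)=0$. So the invertible matrix $J$ maps the finite-dimensional space $\ker\rho_x$ into itself, hence onto itself.
\end{proof}

\subsection{Products, inverses and conjugates}

\begin{lemma}\label{lem:operations}
For $a$ near $0$ in $\Gamma$, the map $\Phi_a$ is a symmetry of $\F$. There are smooth maps $(a,b)\mapsto a*b$, $a\mapsto a^\dagger$ and, for each $\varphi\in\Sym(\F)$, $a\mapsto\varphi^\#a$, defined near the origin and vanishing there, such that
\[
\Phi_a\circ\Phi_b=\Phi_{a*b},\qquad\Phi_a^{-1}=\Phi_{a^\dagger},\qquad\varphi^{-1}\circ\Phi_a\circ\varphi=\Phi_{\varphi^\#a}.
\]
\end{lemma}

\begin{proof}
If $\|a\|_1$ is small, then $\Phi_a$ is a diffeomorphism. By \eqref{eq:omega},
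\[
T_x\Phi_a\circ\rho_x=\rho_{\Phi_a(x)}\circ\big(Y(x,a(x))^{-1}+W(x,a(x))\circ\dd_xa\circ\rho_x\big).
\]
The matrix in parentheses is invertible, so $\Phi_a$ preserves $\F$.

Let $\mu(x,\lambda,\lambda')=\ell(1)$, where $W(x,\ell)\dot\ell=\lambda'$ and $\ell(0)=\lambda$. By \eqref{eq:lift},
\[
t(x,\mu(x,\lambda,\lambda'))=t(t(x,\lambda),\lambda').
\]
We may therefore take $(a*b)(x)=\mu\big(x,b(x),a(\Phi_b(x))\big)$. Since $t(t(x,\lambda),-\lambda)=x$, we may take $a^\dagger=-a\circ\Phi_a^{-1}$.

Since $\varphi$ preserves $\F$, there is a smooth matrix $B$ such that $\rho_{\varphi(y)}=T_y\varphi\circ\rho_y\circ B(y)$ for all $y$. Let $\nu(x,\lambda)=\ell(1)$, where
\[
W(x,\ell)\,\dot\ell=B(t(x,\ell))\,\lambda,\qquad\ell(0)=0 .
\]
By \eqref{eq:lift}, $\varphi(t(x,\ell(\tau)))$ is the integral curve of $X_\lambda$ starting from $\varphi(x)$. Hence $\varphi(t(x,\nu(x,\lambda)))=t(\varphi(x),\lambda)$, and we may take $(\varphi^\#a)(x)=\nu\big(x,a(\varphi(x))\big)$.
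\end{proof}

\section{Division with a fixed loss of derivatives}\label{app:B}

\subsection{Holomorphic division on small balls}

The next lemma runs along a resolution in the manner of cohomology with bounds \cite[\S7.6]{Ho1}. The estimates come from Theorem \ref{thm:malgrange} and the open mapping theorem. We denote by $B(z,h)$ the open ball of center $z$ and radius $h$ in $\mathbb C^n$. Forms are vector-valued, and norms are taken on the ball where the form is given.

\begin{lemma}\label{lem:balls}
Let $P$ be a holomorphic matrix near $z_0\in\mathbb C^n$, and let $j\ge0$. There are a neighborhood $U$ of $z_0$ and numbers $h_0,\vartheta\in(0,1)$ such that, for every $k$, there are $l,m,C$ with the following property.

Let $z\in U$ and $0<h\le h_0$. Let $v$ be a $\bar\partial$-closed $(0,j)$-form on $B(z,h)$ that equals $Pb$ for some smooth form $b$. Then $v=Pb'$ on $B(z,\vartheta h)$ for some smooth $\bar\partial$-closed form $b'$ satisfying
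\[
\|b'\|_k\le Ch^{-m}\|v\|_l .
\]
\end{lemma}

\begin{proof}
We use descending induction on $j$, for all matrices $P$ at once. There is nothing to prove for $j>n$. Choose a neighborhood $\Omega$ of $z_0$ and a holomorphic matrix $P_1$ on it as in item 2 of Theorem \ref{thm:malgrange}. Take $U$ and $h_0$ so small that all our balls lie in a fixed compact subset of $\Omega$, and that the inductive hypothesis for $(P_1,j+1)$ applies. Let $\vartheta_1$ be the constant that it provides.

Let $\chi$ be a cut-off function with compact support in $B(z,h)$, equal to $1$ on $B(z,h/2)$, whose derivatives of order $i$ are $O(h^{-i})$. The form $\chi v=P(\chi b)$ lies in the image of $P$ on $\Omega$, and this image is closed. By the open mapping theorem, for every $k_1$ there is a smooth form $a$ with
\[
Pa=\chi v,\qquad \|a\|_{k_1}\le C\|\chi v\|_{l}\le Ch^{-l}\|v\|_l ,
\]
where the norm of $a$ is taken on $B(z,h)$. Here $l$ and $C$ depend on $k_1$, but not on $z$, $h$ or $v$.

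On $B(z,h/2)$ we have $P\bar\partial a=\bar\partial v=0$. So the $\bar\partial$-closed form $\bar\partial a$ is the product of $P_1$ and a smooth form. By the inductive hypothesis, for every $k_2$ there is a $\bar\partial$-closed form $w$ on $B(z,\vartheta_1h/2)$ with
\[
P_1w=\bar\partial a,\qquad\|w\|_{k_2}\le Ch^{-m_2}\|a\|_{l_2+1},
\]
where $l_2$ and $m_2$ depend on $k_2$.

On the unit ball, $\bar\partial$ maps the smooth $(0,j)$-forms onto the closed $(0,j+1)$-forms. By the open mapping theorem and rescaling, there is a form $u$ on $B(z,\vartheta_1h/4)$ with
\[
\bar\partial u=w,\qquad\|u\|_k\le Ch^{-m_3}\|w\|_{k_2},
\]
provided that $k_2$ is large enough in terms of $k$.

Put $b'=a-P_1u$ and $\vartheta=\vartheta_1/4$. Then $\bar\partial b'=0$, and $Pb'=v$ because $PP_1=0$. Given $k$, choose $k_2$ as above and then $k_1=\max(k,l_2+1)$. The three estimates combine to give the bound on $b'$.
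\end{proof}

\subsection{Division on the torus}

\begin{proposition}\label{prop:torus}
Let $P$ be a real analytic matrix with real entries on $\mathbb T^n=(\R/2\pi\mathbb Z)^n$, acting on smooth vector-valued functions. There are an integer $r$ and a linear map $s$, defined on the image of $P$, such that $Ps(v)=v$ and
\[
\|s(Pa)\|_k\le C_k\|a\|_{k+r}\qquad\text{for all smooth }a\text{ and all }k\geq0 .
\]
\end{proposition}

\begin{proof}
Let $\mathcal E_N$ be the space of real vector-valued trigonometric polynomials with frequencies $|\xi|\le N$. Choose $c>0$ such that the Fourier coefficients of $P$ satisfy $|\widehat P(\xi)|\le Ce^{-3c|\xi|}$. Throughout the proof, $N\ge N_0$, where $N_0\geq2/c$ is large. For $w\in P\mathcal E_N$, put
\[
|w|_N=\sup_{|\mathrm{Im}\,z|\le1/N}|w(z)| .
\]

\medskip\noindent
\textbf{Step 1: division at a given frequency.} We claim that there are an integer $m$ and linear maps $L_N$, from $P\mathcal E_N$ to smooth functions, such that
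\begin{equation}\label{eq:LN}
PL_Nw=w,\qquad\|L_Nw\|_k\le C_kN^{k+m}|w|_N .
\end{equation}

Apply Lemma \ref{lem:balls} with $j=k=0$ and $h=1/(2N)$, and bound the derivatives of $w$ by Cauchy's inequalities. By compactness of $\mathbb T^n$, there are $\vartheta$, $m_0$ and $C$ such that, for every real point $z$, the equation $Pb=w$ has a holomorphic solution on $B(z,\vartheta/N)$ bounded by $CN^{m_0}|w|_N$.

Among the holomorphic solutions on this ball, choose the one of least $L^2$ norm. It depends linearly on $w$. By Cauchy's inequalities, its $C^k$ norm on $B(z,\vartheta/(2N))$ is at most $C_kN^{k+m_0+n}|w|_N$.

Now cover $\mathbb T^n$ by such half-balls, with overlap bounded independently of $N$. Take a subordinate partition of unity whose derivatives of order $i$ are $O(N^i)$, and use it to glue the real parts of the local solutions. This defines $L_N$ and proves \eqref{eq:LN}.

\medskip\noindent
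\textbf{Step 2: an inequality of Bernstein type.} For $b\in\mathcal E_N$, we have
\begin{equation}\label{eq:bernstein}
|Pb|_N\le CN^{n/2}\big(\|Pb\|_{L^2}+e^{-cN}\|b\|_{L^2}\big).
\end{equation}
Indeed, by the Cauchy--Schwarz inequality, the frequencies $|\xi|\le2N$ of $Pb$ contribute at most $CN^{n/2}\|Pb\|_{L^2}$. If $|\xi|>2N$ and $|\eta|\le N$, then $|\xi-\eta|\ge|\xi|/2$, and so
\[
|\widehat{Pb}(\xi)|\le CN^{n/2}e^{-3c|\xi|/2}\|b\|_{L^2}.
\]
Since $1/N\le c/2$, these frequencies contribute at most
\[
CN^{n/2}\|b\|_{L^2}\sum_{|\xi|>2N}e^{-c|\xi|}\le CN^{n/2}e^{-cN}\|b\|_{L^2}.
\]

\medskip\noindent
\textbf{Step 3: a linear decomposition of the image.} Put $N_j=2^jN_0$ and $\varepsilon_j=e^{-cN_j}$. For $v$ in the image of $P$, let $b_j\in\mathcal E_{N_j}$ be the unique minimizer of
\[
b\longmapsto\|Pb-v\|_{L^2}^2+\varepsilon_j^2\|b\|_{L^2}^2 .
\]
It depends only on $v$, and it does so linearly. If $v=Pa$, compare $b_j$ with the Fourier truncation of $a$ at frequency $N_j$. Since $\varepsilon_j\le C_lN_j^{-l}$ for every $l$, we obtain
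\begin{equation}\label{eq:tikhonov}
\|Pb_j-v\|_{L^2}+\varepsilon_j\|b_j\|_{L^2}\le C_lN_j^{-l}\|a\|_l\qquad\text{for all }l\geq0.
\end{equation}

Put $b_{-1}=0$ and $w_j=P(b_j-b_{j-1})\in P\mathcal E_{N_j}$. We have $\varepsilon_j\le\varepsilon_{j-1}$, so \eqref{eq:bernstein} and \eqref{eq:tikhonov} give
\[
|w_j|_{N_j}\le C_lN_j^{n/2-l}\|a\|_l .
\]
Fix an integer $r>m+n/2$, and define
\[
s(v)=\sum_{j\ge0}L_{N_j}w_j .
\]
By \eqref{eq:LN} with $l=k+r$, the $j$-th term has $C^k$ norm at most $C_kN_j^{m+n/2-r}\|a\|_{k+r}$. The series therefore converges in every $C^k$ norm and satisfies the required estimate. Finally, $Ps(v)=\lim_jPb_j=v$ by \eqref{eq:tikhonov}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:analytic}}

Take a chart, centered at a given point, in which $\F$ has real analytic generators. Let $P^0(x)$ be the matrix whose columns are these generators. For small $\delta>0$, the matrix
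\[
P(y)=P^0(\delta\sin y_1,\dots,\delta\sin y_n)
\]
is real analytic on $\mathbb T^n$. The substitution $x_i=\delta\sin y_i$ identifies the open cube $Q=(-\delta,\delta)^n$ with an open subset of $\mathbb T^n$. On $Q$, there are smooth matrices $G$ and $G'$ such that $\rho=PG$ and $P=\rho G'$.

Cover $M$ by finitely many such cubes $Q_i$, with matrices $P_i$, $G_i$, $G_i'$. Let $s_i$ be the maps given by Proposition \ref{prop:torus}. Choose a partition of unity $\chi_i$ and functions $\chi_i'$, all compactly supported in $Q_i$, with $\chi_i'\chi_i=\chi_i$.

If $v=\rho(a)$, then $\chi_iv=P_i(\chi_iG_ia)$. After extension by zero, $\chi_iv$ thus lies in the image of $P_i$ on the torus. Define
\[
s(v)=\sum_i\chi_i'\,G_i'\,s_i(\chi_iv).
\]
This map is linear in $v$, and $\rho(s(v))=\sum_i\chi_i'\chi_iv=v$. Applying Proposition \ref{prop:torus} to the functions $\chi_iG_ia$ gives $\|s(v)\|_k\le C_k\|a\|_{k+r}$, with $r$ independent of $k$. So $\F$ is tame.

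By item 1 of Theorem \ref{thm:malgrange}, a $C^\infty$ limit of elements of $\F$ lies in the image of $P_i$ on each $Q_i$. It then belongs to $\F$, by the partition of unity. So $\F$ is closed, and the open mapping theorem identifies the topology of $\Gamma/\K$ with the induced one. The last assertion follows from Theorem \ref{thm:main}.\qed

\end{document}
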